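\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\ve}{\varepsilon}
\newcommand{\ov}{\overline}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}

\title{Sharp regularity of the blow-up set\\ of embedded minimal disks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the set where the curvatures of a sequence of embedded minimal disks in $\R^3$ blow up is locally contained in a $C^1$ curve whose tangent has modulus of continuity $t\log\log(1/t)$. We also construct a sequence for which this modulus cannot be improved. In particular, the blow-up set need not lie in a $C^{1,1}$ curve. This answers a question of White.
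\end{abstract}

\section{Introduction}

This paper determines the regularity of the singular set in the local version of the Colding--Minicozzi lamination theorem; see Theorems~\ref{main} and~\ref{example} below. Colding and Minicozzi~\cite{cm4} showed that the curvatures of a sequence of embedded minimal disks blow up on a subset of a Lipschitz curve. Meeks~\cite{me} proved that when the limit is a foliation, this set is a $C^{1,1}$ curve orthogonal to the leaves. Meeks and Weber~\cite{mw} showed that every $C^{1,1}$ curve occurs in this way.

In general the blow-up set has gaps. It can be a single point~\cite{cmex}, or any closed subset of a line~\cite{hw,kl}. White~\cite{wh} proved that it is always contained in a $C^1$ curve, and asked whether $C^1$ can be replaced by $C^{1,1}$. To our knowledge his theorem was the best general result. We show that the answer is no, and that it fails by exactly an iterated logarithm.

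A {\em disk in} an open set $U\subset\R^3$ will mean a minimal surface that is properly embedded in $U$ and homeomorphic to an open disk. We call a sequence $D_n$ of disks in $U$ {\em convergent} if there is a relatively closed set $K\subset U$, the {\em blow-up set}, with two properties. First, each $p\in K$ is a limit of points $p_n\in D_n$ with $|A_{D_n}|(p_n)\to\infty$. Second, in $U-K$ the $D_n$ have locally bounded curvature and converge to a minimal lamination. Every sequence of disks has a convergent subsequence. For small $t>0$ let
\[
\omega(t)=t\log\log(1/t).
\]

\begin{theorem}[Regularity of the blow-up set]\label{main}
There are constants $C,\delta_0>0$ with the following property. Let $K$ be the blow-up set of a convergent sequence of disks in $U$. For $p\in K$, let ${\bf n}(p)$ be a unit normal at $p$ to the leaf of the limit that extends smoothly across $p$. If $p,q\in K$, $\B(p,R)\subset U$ and $0<|q-p|\leq\delta_0R$, then
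\[
|{\bf n}(p)\times{\bf n}(q)|\leq C\,\frac{|q-p|}{R},\qquad
\Big|{\bf n}(p)\times\frac{q-p}{|q-p|}\Big|\leq C\,\omega\Big(\frac{|q-p|}{R}\Big).
\]
Consequently, $K$ is locally contained in a curve of class $C^{1,\omega}$, and hence of class $C^{1,\alpha}$ for all $\alpha<1$.
\end{theorem}

\begin{theorem}[Sharpness]\label{example}
There are a constant $c>0$ and a convergent sequence of disks in $\B(1/2)$ whose blow-up set $K$ contains disjoint vertical segments $I_1,I_2,\dots$, converging to a point of $K$, with the following property. If $p_j$ is the top end point of $I_j$ and $q_j$ is the bottom end point of $I_{j+1}$, then the horizontal component of $q_j-p_j$ has length at least
\[
c\,|q_j-p_j|\;\omega(|q_j-p_j|).
\]
Hence no $C^1$ curve containing $K$ has a tangent with modulus of continuity $o(\omega)$. In particular, $K$ is not contained in a $C^{1,1}$ curve.
\end{theorem}

Our starting point is the method of Meeks and Tinaglia in~\cite{mt}. They rescale a disk at points of large curvature, obtain a helicoid or a foliation with a straight singular line, and deduce a chord arc bound. For minimal disks these tools go back to~\cite{cm4,cmcy,me,mr}, and we recall them in Section~\ref{sec:pre}. In Section~\ref{sec:main} we combine them with the vanishing of flux on a disk. The chord arc bound joins two blow-up points by a short path. We move certain holomorphic integrals from this path to a spiral far from the singular set, and sum them turn by turn.

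The iterated logarithm has a simple source. Across a gap of length $d$, the disk contains a multi-valued graph that is conformally a strip of width $\log(1/d)$, on which the height oscillates by $O(d)$. The conjugate of the height can then reach size $d\log\log(1/d)$. Tilting the sheets by an angle of order $d$ turns this vertical flux into a horizontal displacement. The examples in Section~\ref{sec:ex} realize this effect. Like the bent helicoids of~\cite{mw} they solve a Bj\"orling problem, and as in~\cite{cmex,kl} their pitch varies along the core curve.

\section{Preliminaries.}\label{sec:pre}

We use the following notation.
\begin{itemize}
\item $\R^3=\C\times\R$ has coordinates $z=x_1+ix_2$ and $x_3$. The {\em slope} of a plane is the norm of its gradient as a graph over $\C$.
\item $\B(p,R)$ is the open ball of radius $R$ about $p$, and $\B(R)=\B(\vec0,R)$.
\item $\dist_D$ is the intrinsic distance of $D$, and $|A_D|$ is the norm of its second fundamental form.
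\item $a\lesssim b$ and $a=O(b)$ mean $|a|\leq Cb$ for an absolute constant $C$.
\end{itemize}

An oriented disk has zero flux, so its Weierstrass integrals are single valued. Thus there are holomorphic functions $\xi,\eta,F$ and a meromorphic function $g$ with
\begin{equation}\label{weier}
z=\ov\xi-\eta,\qquad x_3=2\re F,\qquad dF=g\,d\xi,\qquad d\eta=g\,dF.
\end{equation}
The length element is $|d\xi|+|d\eta|\geq|dF|$, and $\nu=(-2g,1-|g|^2)$ is a normal vector. Reversing the orientation replaces $(\xi,\eta,F)$ by $(-\ov\eta,-\ov\xi,\ov F)$. On a graph $x_3=u(z)$, oriented so that $|g|<1$,
\begin{equation}\label{graph}
u_{\ov z}=\frac{g}{1-|g|^2},\qquad d\xi=\frac{d\ov z+\ov g^2dz}{1-|g|^4}.
\end{equation}
So $g$ and the coefficients of $d\xi,d\eta,dF$ are smooth functions of $\nabla u$, and those of $d\eta$ vanish to second order at $\nabla u=0$.

By the convex hull property, the components of the intersection of a disk with a ball in its domain are again disks. We apply the following results to such components.

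\begin{theorem}\label{cited}
There is a $C>1$ such that the following hold.
\begin{enumerate}[1.]
\item {\rm(Chord arc bound; \cite[Theorem 0.5]{cmcy}, in the form of \cite[Theorem 1.2]{mt}.)} Let $D$ be a compact embedded minimal disk, $y\in D$ and $R>r_0>0$. If $\dist_D(y,\partial D)\geq CR$ and $|A_D|(y)>1/r_0$, then $\frac13\dist_D(x,y)\leq\frac12|x-y|+r_0$ whenever $\dist_D(x,y)<R$.
\item {\rm(\cite[Corollary 0.4]{cm4}.)} If two disjoint disks in $\B(y,R)$ both meet $\B(y,R/C)$, then both satisfy $|A|\leq C/R$ in $\B(y,R/C)$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{chord}
There is a $C_0$ such that if $D$ is a disk in an open set containing $\B(y,1)$, $y\in D$ and $|A_D|(y)\geq 1/s\geq C_0$, then
\[
\dist_D(x,y)\leq C_0(|x-y|+s)\qquad\text{for all }x\in D\cap\B(y,1/C_0).
\]
\end{corollary}

\begin{proof}
Item~1, with $r_0=2s$, gives the inequality on the component through $y$ of the intersection of $D$ with a ball of fixed radius about $y$. By item~2, no other component comes close to $y$.
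\end{proof}

\begin{theorem}[{\cite[Theorem 0.2]{cm2}}]\label{multi}
Given $\ve'>0$, there is a $C'$ with the following property. Let $D$ be a disk in $\B(1)$ with $\vec0\in D$ and $|A_D|(\vec0)\geq1/s>C'^2$. Then, after a rotation, $D$ contains a $2$-valued graph over $\{C's\leq|z|\leq1/C'\}$ that has slope at most $\ve'$ and lies in $\{|x_3|\leq\ve'|z|\}$.
\end{theorem}

\begin{theorem}[Limit lamination theorem; \cite{cm4,me,mr}, see {\cite[Theorem 1.1]{mt}}]\label{limit}
Let $D_n$ be disks in $\B(R_n)$, where $R_n\to\infty$, with $\vec0\in D_n$ and $|A_{D_n}|(\vec0)\geq1$. Then a subsequence does one of the following.
\begin{enumerate}[A.]
\item It converges smoothly, with multiplicity one, to a helicoid.
\item It converges to a foliation by parallel planes. The curvature blows up at every point of the line through $\vec0$ orthogonal to the planes, and is locally bounded elsewhere.
\end{enumerate}
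\end{theorem}

Fix $\ve=1/100$. The plane over which Theorem~\ref{multi}, with $\ve'=\ve/100$, produces a graph around a point $y$ will be called a {\em base plane} at $y$. Let $\Lambda$ be large. For a disk $D$ in $\B(2)$, we say that the coordinates are {\em adapted} if there is a point $y_0\in D\cap\B(\Lambda^{-2})$ with $|A_D|(y_0)\geq\Lambda^2$ whose base plane makes an angle at most $\ve/10$ with the horizontal. Put
\[
\cC(y,s)=\{\Lambda s\leq\rho\leq1/\Lambda,\ |x_3-x_3(y)|\leq\rho\},\qquad\text{where }\rho=|z-z(y)|.
\]

\begin{lemma}\label{cone}
If $\Lambda$ is large enough, the following hold in adapted coordinates for every $y\in D\cap\B(\Lambda^{-2})$ with $|A_D|(y)\geq1/s$.
\begin{enumerate}[(a)]
\item On $D\cap\cC(y,s)$, the tangent plane has slope at most $\ve$ and $|A_D|\leq1/\rho$.
\item If two distinct points of $D\cap\cC(y,s)$ lie on one vertical line, then the vertical separation $w$ of the sheets through them satisfies $|\nabla w|\leq\ve w/\rho$ there.
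\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $s\leq\Lambda^{-2}$. The base planes at $y$ and $y_0$ make an angle at most $\ve/10$, since otherwise the two $2$-valued graphs would cross. So the graph at $y$ has slope at most $\ve/2$.

Suppose that the lemma fails for $\Lambda=n$ at a point with $\rho=\rho_n$. Then $\rho_n\to0$ and $\rho_n/s_n\to\infty$. Translate $y$ to $\vec0$ and dilate by $1/\rho_n$. We are in case~B of Theorem~\ref{limit}. Because of the $2$-valued graphs, the limit planes have slope at most $\ve/2$. The singular line therefore stays away from the bad point, and (a) holds there for large $n$.

In (b), if the two sheets converge to different planes, then $w$ converges to a positive constant. If they converge to the same plane, then $w$, normalized at the bad point, converges to a positive harmonic function on the universal cover of the punctured plane. This cover is conformally $\C$, so the function is constant. In both cases (b) holds for large $n$.
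\end{proof}

We fix $\Lambda$ from now on. The next lemma follows two nearby sheets inward until the chord arc bound joins them by a short path.

\begin{lemma}\label{descent}
There is a $\delta_1>0$ such that the following holds in adapted coordinates. Let $R\leq\delta_1$, and let $y\in D\cap\B(\delta_1)$ satisfy $|A_D|(y)\geq2\Lambda/R$. Let $x,x'\in D$ be distinct points on one vertical line, with $|z(x)-z(y)|=R$ and with heights within $R/2$ of the height of $y$. Put
\[
w=|x-x'|,\qquad t=R\,(w/R)^{1/(1+2\ve)}.
\]
Then there is a path in $\C$ of length $O(R)$ that lifts to $D$ starting at $x$ and at $x'$, along sheets $u,u'$ of slope at most $\ve$, such that $\int|\nabla u-\nabla u'|\lesssim t$ along the path. The end points of the two lifts are at intrinsic distance $O(t)$.
\end{lemma}

\begin{proof}
We first show that there is a $\delta>0$ such that if $R\leq\delta$ and $w\leq\delta R$, then some $y'\in D\cap\B(y,R)$ satisfies
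\[
|A_D|(y')\geq4\Lambda/R,\qquad|z(y')-z(y)|\leq R/10,
\]
and has height within $R/10$ of the heights of $x$ and $x'$. If not, dilate a sequence of counterexamples about $y$ by $1/R$. The points $x,x'$ have the same limit, so case~A of Theorem~\ref{limit} does not occur. By Lemma~\ref{cone}(a), the limit planes have slope at most $\ve$. Let $y_\infty$ be the point where the plane through $\lim x$ meets the singular line. Points of large curvature converging to $y_\infty$ have the required properties, which is a contradiction.

Given $y'$, move $z(x)$ straight toward $z(y')$ until it is at distance $R/2$ from $z(y')$. The two lifts stay in $\cC(y',R/(4\Lambda))$. Their end points satisfy the hypotheses of the lemma with $y'$ and $R/2$ in place of $y$ and $R$. By Lemma~\ref{cone}(b), the separation changes by a factor between $4^{-\ve}$ and $4^\ve$, and its gradient has integral $O(w)$ along the segment.

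Repeat this step, with radii $R_i=2^{-i}R$ and separations $w_i$, and stop at the first $i$ with $w_i>\delta R_i$. Such an $i$ exists because $w_i\geq4^{-\ve i}w$. Since $w_i\leq w(R/R_i)^{2\ve}$, the last radius is $O(t)$. Corollary~\ref{chord} then bounds the intrinsic distance between the last two points. Finally,
\[
\int|\nabla u-\nabla u'|\lesssim\sum_i\min\{R_i,\ w(R/R_i)^{2\ve}\}\lesssim t.\qedhere
\]
\end{proof}

We also need a discrete form of an inequality of Young~\cite{yo}.

\begin{lemma}\label{young}
Let $\tau_k<\dots<\tau_l$, and suppose that $|a_j-a_i|$ and $|b_j-b_i|$ are at most $|\tau_j-\tau_i|^{3/4}$ for all $i,j$. Then
\[
\sum_{i=k}^{l-1}a_i(b_{i+1}-b_i)=a_k(b_l-b_k)+O\big((\tau_l-\tau_k)^{3/2}\big).
\]
\end{lemma}

\begin{proof}
If there are $j$ interior indices, then one of them has neighbors whose values of $\tau$ differ by at most $2(\tau_l-\tau_k)/j$. Deleting it changes the sum by at most $(2(\tau_l-\tau_k)/j)^{3/2}$. Delete the interior indices one at a time and sum over $j$.
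\end{proof}

\section{Proof of the regularity theorem.}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{main}]
We may assume that $p=\vec0$ and $R=2$. Put $d=|q-p|$ and $\lambda=\log(1/d)$. Choose $p_n\to p$ and $q_n\to q$ in $D_n$ where the curvature tends to infinity. We pass to subsequences freely, and $n$ is always large depending on $d$.

We first recall how the leaves through $p$ and $q$ arise. The $2$-valued graphs at $p_n$ converge to a $2$-valued graph over a punctured disk of fixed radius, lying in a cone. By Lemma~\ref{cone}(b), its separation satisfies $w(z)\leq t^{-\ve}w(tz)\lesssim t^{1-\ve}$ for $0<t<1$. So $w=0$. By Bers' theorem~\cite{be}, the limit extends to a smooth minimal graph $L_p$ through $p$. Two such graphs cannot cross, so the germ of $L_p$ is unique. Rotate so that $L_p$ is horizontal at $p$. These coordinates are adapted for large $n$.

On a disk of fixed radius, $L_p$ and $L_q$ are graphs of functions $u_p$ and $u_q$ with bounded derivatives. Lemma~\ref{cone}(a) shows that
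\begin{equation}\label{conep}
|x_3(q)|\geq|z(q)|,
\end{equation}
so $q\notin L_p$. The two graphs do not cross, so they are disjoint, say $u_p<u_q$. The Harnack inequality gives
\begin{equation}\label{harnack}
u_q-u_p\lesssim d,\qquad|\nabla u_q-\nabla u_p|\lesssim d.
\end{equation}
This proves the first inequality of the theorem. For the second we must show that $|z(q)|\lesssim d^2\log\lambda$.

Below, $r>0$ is a small absolute constant, and $\Lambda_1\ll\Lambda_2$ are large absolute constants.

\begin{claim}\label{ramp}
For either choice of side, up or down, $D_n$ contains a multi-valued graph $u$ over $\{\Lambda_1d/2\leq|z|\leq8r\}$ whose normal points to that side, with the following property. It has consecutive sheets $u_0<u_1<\dots<u_N$, where $N$ depends on $n$, such that $u_0\to u_p$ and $u_N\to u_q$. This convergence persists when $u_0$ and $u_N$ are continued through any fixed number of turns.
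\end{claim}

\begin{proof}
Let $I$ be the vertical segment over $z=r$ between the heights $u_p(r)-d$ and $u_q(r)+d$. By Lemma~\ref{cone}, $D_n$ meets $I$ transversely in finitely many points, and the circle $|z|=r$ lifts to $D_n$ from each of them. These lifts stay within $O(d)$ of $L_p$. They define an order preserving return map $T$.

The map $T$ has no fixed point. Indeed, by Rad\'o's theorem a closed lift would bound a graph in $D_n$. By the maximum principle, this graph would pass within $O(d)$ of $p$. By Corollary~\ref{chord}, $p_n$ would lie in it near its center, where the curvature is bounded. This is a contradiction.

The $2$-valued graph at $p_n$ meets $I$ in two points that converge to $L_p$. Since $D_n$ separates a ball about $p$, the normals alternate along $I$. So there is a point $x\in D_n\cap I$, converging to $L_p$, whose normal points to the chosen side. Orient the circle so that $Tx>x$. Choose $x'\in D_n\cap I$ converging to $L_q$; then $Tx'$ converges to $L_q$ as well. The increasing orbit of $x$ eventually passes $x'$. If $T^Nx$ is its first point above $x'$, then $T^Nx\leq Tx'$, so $T^Nx$ converges to $L_q$.

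The sheets through $x$ and $T^Nx$ converge to $L_p$ and $L_q$ along every path that avoids $p$ and $q$. The sheets through the other points $T^kx$ are trapped between these two. By Lemma~\ref{cone}(a) and \eqref{harnack}, they continue as graphs over the stated annulus.
\end{proof}

Fix one such graph $u$. After a reflection in a vertical plane, we may assume that its sheets rise as $\arg\ov z$ increases. Orient $D_n$ so that $|g|<1$ on this graph, and normalize \eqref{weier} by $\xi(p_n)=0$ and $\im F(p_n)=0$. We will prove that
\begin{equation}\label{goal}
|\eta(q_n)-\eta(p_n)|\lesssim d^2\log\lambda .
\end{equation}
The graph whose normal points to the other side induces the opposite orientation, and so gives the same bound for $\xi(q_n)-\xi(p_n)$. Since $z=\ov\xi-\eta$, this will prove the required bound on $z(q)$.

Orient $L_p$ so that $|g|<1$, and let $\xi_0,\eta_0,F_0$ be its Weierstrass functions, vanishing at $p$. Then $\xi_0$ is a conformal coordinate on $L_p$. Write the function $g$ of $L_p$ as $g_0(\xi_0)$. The function $g_0$ is holomorphic on a disk of fixed radius, and $g_0(0)=0$.

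By Corollary~\ref{chord}, $g_0(\xi)$ is defined on the component through $p_n$ of the intersection of $D_n$ with a small fixed ball about $p$. This component is simply connected, and for small $r$ it contains all the paths used below. On it we define holomorphic functions $\Phi$, $E$ and $H_m$ ($m\geq0$), vanishing at $p_n$, by
\begin{gather*}
d\Phi=g_0(\xi)\,dF,\qquad dH_m=(\xi/r)^m\big(dF-g_0(\xi)\,d\xi\big),\\
dE=d\eta-2g_0(\xi)\,dF+g_0(\xi)^2d\xi.
\end{gather*}
With $G=g-g_0(\xi)$, we have $dH_m=(\xi/r)^mG\,d\xi$ and $dE=G^2d\xi$. Corollary~\ref{chord} joins $p_n$ to $q_n$ by a path of length $O(d)$, and $g_0(\xi)=O(d)$ along this path. Hence
\begin{equation}\label{etaE}
\eta(q_n)-\eta(p_n)=E(q_n)+O(d^2).
\end{equation}

Next we use $\log\xi$ as a coordinate on the graph $u$. We have $u-u_p=O(d)$, so interior estimates give
\begin{equation}\label{close}
|\nabla^j(u-u_p)|\lesssim d\,|z|^{-j},\qquad j=0,1,2,\quad\Lambda_1d\leq|z|\leq4r.
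\end{equation}
At $|z|=\Lambda_1d$, both $\eta$ and $\eta_0$ are $O(d)$ by Corollary~\ref{chord}. By \eqref{graph} and \eqref{close}, the radial derivative of $\eta-\eta_0$, as a function of $z$, is $O\big((|z|+d/|z|)\,d/|z|\big)$. Therefore
\begin{equation}\label{xi}
\xi=\xi_0(z)+O(d)
\end{equation}
on every sheet. Put $\rho_0=\Lambda_2d$. By \eqref{graph} and \eqref{xi}, $\zeta=\log\xi$ is a small $C^1$ perturbation of $\log\ov z$ where $|z|\geq\rho_0/4$. So it is a conformal coordinate on a part of the graph, with range
\[
Q=\{\log(\rho_0/2)\leq\re\zeta\leq\log2r,\ -\lambda\leq\im\zeta\leq2\pi N+\lambda\}.
\]
By \eqref{close} and \eqref{xi}, on $Q$ we have
\begin{equation}\label{basic}
|G|\lesssim d/|\xi|,\qquad|g|\lesssim|\xi|+d/|\xi|,\qquad|\re H_0|\lesssim d.
\end{equation}
Let $x_k$ be the point $\zeta=\log r+2\pi ik$. It lies on the sheet $u_k$.

\begin{claim}\label{sup}
For $0\leq k\leq N$ we have $|H_0(x_k)|\lesssim d\log\lambda$, and $|H_m(x_k)|\lesssim d/m$ for $m\geq1$. Moreover,
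\begin{equation}\label{ends}
E(q_n)=E(x_N)-E(x_0)+O(d^2).
\end{equation}
\end{claim}

\begin{proof}
At the point $\zeta=\log\rho_0+2\pi ik$, Corollary~\ref{chord} gives $|H_m|\lesssim2^{-m}d$. We integrate from this point to $x_k$. For $m\geq1$ we use $|G|\lesssim d/|\xi|$. For $m=0$, the bound on $\re H_0$ gives
\[
|dH_0/d\zeta|\lesssim d/\dist(\zeta,\partial Q),
\]
whose integral is $O(d\log\lambda)$.

To prove \eqref{ends}, continue the sheet $u_N$ from $x_N$ straight toward $z(q)$, stopping at a distance $\delta\ll d$ from it. This sheet converges to $L_q$. Equation~\eqref{xi} holds along the whole path, because $\xi$ and $\xi_0(z)$ are both $O(d)$ where $|z|\leq\Lambda_1d$. So $G=O(d)$ by \eqref{harnack}, and $E$ changes by $O(d^2)$. By Corollary~\ref{chord}, the end point is joined to $q_n$ by a path of length $O(\delta)$. Taking $\delta=d^2$ gives $E(q_n)-E(x_N)=O(d^2)$. The same argument on $u_0$ gives $E(x_0)=O(d^2)$.
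\end{proof}

Expand $G$ on the $k$-th turn of the spiral $|\xi|=r$ in a Fourier series, with coefficients
\[
c_{k,m}=\frac1{2\pi}\int_0^{2\pi}G(\log r+2\pi ik+i\theta)\,e^{-im\theta}\,d\theta,\qquad m\in\mathbb Z.
\]
For $m\geq0$ we have $H_m(x_{k+1})-H_m(x_k)=2\pi ir\,c_{k,-1-m}$. So Parseval's formula gives
\begin{equation}\label{turn}
E(x_{k+1})-E(x_k)=2\sum_{m\geq0}c_{k,m}\big(H_m(x_{k+1})-H_m(x_k)\big).
\end{equation}
By \eqref{basic}, Cauchy's estimate and an integration by parts,
\begin{equation}\label{ckm}
|c_{k,m}|\lesssim d/(m+1),\qquad m\geq0.
\end{equation}

The number $N$ is unbounded as $n\to\infty$, so \eqref{turn} must be summed by parts. For this we compare different sheets. Given $0\leq k<l\leq N$, put
\[
h=h(k,l)=u_l(r)-u_k(r)\lesssim d.
\]
For a function $f$ on $Q$, let $\Delta f=f(\zeta+2\pi il)-f(\zeta+2\pi ik)$, regarded as a function of $\xi=e^\zeta$ for $|\im\zeta|\leq4\pi$.

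Two points with the same $\xi$ have values of $z$ that differ by $\Delta\eta$. By Lemma~\ref{cone}(b), $u_l-u_k\lesssim h|z|^{-\ve}$ and $|\nabla(u_l-u_k)|\lesssim h|z|^{-1-\ve}$. By \eqref{close}, $|\nabla^2u|\lesssim1+d/|z|^2$. Using also $d\eta=g^2d\xi$, we obtain
\begin{equation}\label{ode}
|\Delta g|\lesssim\frac{h}{|\xi|^{1+\ve}}+\Big(1+\frac d{|\xi|^2}\Big)|\Delta\eta|,\qquad
\Big|\frac{d(\Delta\eta)}{d\xi}\Big|\lesssim\Big(|\xi|+\frac d{|\xi|}\Big)|\Delta g|.
\end{equation}
Near the circle $|\xi|=r$, Gronwall's inequality turns \eqref{ode} into $|\Delta g|\lesssim h+|\Delta\eta(r)|$. Since $\Delta G=\Delta g$, it follows as for \eqref{ckm} that
\begin{equation}\label{dc}
|c_{l,m}-c_{k,m}|\lesssim\frac{h+|\Delta\eta(r)|}{m+1},\qquad m\geq0.
\end{equation}

\begin{claim}\label{holder}
For real $\xi\in[\rho_0,r]$ we have $|\Delta\eta(\xi)|\lesssim h^{3/4}$. Also,
\[
\int_{\rho_0}^r|\Delta g|\,d\xi\lesssim h^{3/4},\qquad|\Delta\Phi(\rho_0)|\lesssim d\,h^{3/4},\qquad|\Delta H_m(r)|\lesssim\frac{h^{3/4}}{m+1}.
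\]
\end{claim}

\begin{proof}
Let $x$ be the point $\zeta=\log\rho_0+2\pi ik$, and let $x'$ be the point of $u_l$ above it. Apply Lemma~\ref{descent} with $y=p_n$. Here $R$ is comparable to $d$ and $w\lesssim hd^{-\ve}$, so $t\lesssim h^{3/4}$. We get a path from $x$ to $x'$ that consists of two lifts of one plane path, joined by an arc of length $O(t)$. It has length $O(d)$, and $\xi=O(d)$ on it.

By \eqref{graph}, the values of $\xi$ and of $\eta$ at corresponding points of the two lifts differ by $O(t)$. Hence, for holomorphic $f$, the integral of $f(\xi)\,dF$ over the path is
\[
O\big(t\,(\sup|f|+d\sup|f'|)\big),
\]
where the suprema are taken over a disk of radius $O(d)$ about $0$. Moving $x'$ a distance $O(t)$ brings it to the point $\zeta=\log\rho_0+2\pi il$. Primitives of the forms $f(\xi)\,d\xi$ are functions of $\xi$, so they do not contribute to $\Delta$. Thus at $\xi=\rho_0$,
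\[
|\Delta\eta|\lesssim h^{3/4},\qquad|\Delta\Phi|\lesssim d\,h^{3/4},\qquad|\Delta H_m|\lesssim2^{-m}h^{3/4}.
\]

Now integrate \eqref{ode} from $\rho_0$ to $r$. The function $(\xi+d/\xi)(1+d/\xi^2)$ has bounded integral, and $hd^{-\ve}\lesssim h^{3/4}$. So Gronwall's inequality gives the bound on $\Delta\eta$, and then \eqref{ode} gives the bound on $\int|\Delta g|$. Finally, $d(\Delta H_m)=(\xi/r)^m\Delta g\,d\xi$. The interval $[\rho_0,r/2]$ contributes $O(2^{-m}h^{3/4})$ to this integral, and $|\Delta g|\lesssim h^{3/4}$ on $[r/2,r]$. This gives the last bound.
\end{proof}

By \eqref{dc} and Claim~\ref{holder}, Lemma~\ref{young} applies to each term of \eqref{turn}, with $\tau_i=u_i(r)$. The errors are $O(h^{3/2}/(m+1)^2)$. Summing over $m$, we get
\begin{equation}\label{block}
E(x_l)-E(x_k)=2\sum_{m\geq0}c_{k,m}\big(H_m(x_l)-H_m(x_k)\big)+O(h^{3/2}).
\end{equation}
There is no error term when $l=k+1$. We use \eqref{block} to improve the bound on $\Delta\eta(r)$.

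\begin{claim}\label{better}
$|\Delta\eta(r)|\lesssim h+d^{3/4}h^{3/4}$.
\end{claim}

\begin{proof}
By the definition of $E$, $\Delta\eta=\Delta E+2\Delta\Phi$. From \eqref{block}, \eqref{ckm} and Claim~\ref{holder},
\[
|\Delta E(r)|\lesssim d\,h^{3/4}+h^{3/2}\lesssim d^{3/4}h^{3/4}.
\]
Since $dE=G^2d\xi$ and $|G|\lesssim d/\xi$, Claim~\ref{holder} gives, for $\rho_0\leq\rho\leq r$,
\[
|\Delta E(\rho)|\lesssim d^{3/4}h^{3/4}+(d/\rho)\,h^{3/4}.
\]
Since $d(\Delta\Phi)=g_0\,\Delta g\,d\xi$ and $|g_0|\lesssim\xi$, equation~\eqref{ode} and Claim~\ref{holder} give
\[
|\Delta\Phi(\rho)|\lesssim h+d\lambda\,h^{3/4}+\int_{\rho_0}^\rho|\Delta\eta|\,d\xi.
\]
Add these two bounds and apply Gronwall's inequality. The term $(d/\rho)h^{3/4}$ has integral $O(d\lambda h^{3/4})$, and $d\lambda\lesssim d^{3/4}$.
\end{proof}

We can now prove \eqref{goal}. Choose indices $0=k_0<\dots<k_J=N$ greedily, so that each block $[k_{j-1},k_j]$ either is a single turn or has $h_j:=h(k_{j-1},k_j)\leq d^2$. Any two consecutive blocks have total height more than $d^2$, so $J\lesssim1/d$. Apply \eqref{block} on each block. The errors add up to $O(Jd^3)=O(d^2)$.

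By \eqref{dc}, Claim~\ref{better} and H\"older's inequality,
\[
(m+1)\sum_j|c_{k_j,m}-c_{k_{j-1},m}|\lesssim\sum_j\big(h_j+d^{3/4}h_j^{3/4}\big)\lesssim d+d^{3/2}J^{1/4}\lesssim d.
\]
Summation by parts in $j$, together with \eqref{ckm} and Claim~\ref{sup}, now gives
\[
|E(x_N)-E(x_0)|\lesssim d^2+\sum_{m\geq0}\frac d{m+1}\,\max_k|H_m(x_k)|\lesssim d^2\log\lambda.
\]
With \eqref{etaE} and \eqref{ends}, this proves \eqref{goal}, and so the second inequality of the theorem.

It remains to construct the curve. Fix a point of $K$ and take its normal as the vertical direction. By the two inequalities, $K$ is near this point a graph $z=f(x_3)$ over a closed subset of $\R$. Let $f_1(x_3)$ be the horizontal part of ${\bf n}$ divided by its vertical part. Then $f_1$ is Lipschitz, and
\[
|f(t')-f(t)-f_1(t)(t'-t)|\leq C|t'-t|\,\omega(|t'-t|).
\]
By the Whitney--Glaeser extension theorem~\cite{gl}, $f$ extends to a $C^{1,\omega}$ function. This completes the proof.
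\end{proof}

\section{Sharpness of the regularity theorem.}\label{sec:ex}

\subsection{Bent helicoids of variable pitch.}

We write $s=\theta+iy$. In the next proposition, $\varphi$ is the pitch of a helicoid and $a$ is the tilt of its axis. Condition~(iii) compares the change of tilt with the separation of the sheets only in the upper half of the strip. This leaves room for $a$ to be much larger than $\varphi$ on the real axis.

\begin{proposition}\label{embed}
There are $\delta,Y_0>0$ with the following property. Let $Y\colon\R\to[Y_0,\infty)$ be continuous, and let $S=\{|y|\leq Y(\theta)\}$. Let $\varphi$ and $a$ be holomorphic near $S$, with $\varphi$ real and bounded below by a positive constant on $\R$. Suppose that on $S$, with $Y=Y(\theta)$,
\begin{enumerate}[(i)]
\item $|\varphi'|\leq\delta\re\varphi$ \ and \ $|\varphi(\theta+iY)|\,e^Y=1$;
\item $|a|+|a'|\leq e^{-Y/2}$;
\item $e^y|\varphi a'|\leq\delta e^{-(Y-y)/2}\re\varphi$ \ for $y\geq0$.
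\end{enumerate}
Let $c\colon\R\to\C\times\R$ be the curve with
\begin{equation}\label{core}
c(0)=\vec0,\qquad c'=\big(-4a\varphi,\ 2\varphi(1-|a|^2)\big),
\end{equation}
and suppose that $|z|\leq1/4$ on $c$. Then there is a disk $D$ in $\B(1/2)$ that contains the component of $c\cap\B(1/2)$ through $\vec0$, and $|A_D|(c(\theta))\gtrsim1/\varphi(\theta)$ on this component.
\end{proposition}

\begin{proof}
Put $b(s)=\ov{a(\ov s)}$ and
\[
v^0=\varphi\,(-2b,\,2a,\,1-ab),\qquad v^-=\varphi\,(1,\,a^2,\,a),\qquad v^+=\varphi\,(b^2,\,1,\,-b).
\]
For $\tau\in\R$, let $\sigma=s+\tau$ and consider the Weierstrass data
\[
(d\xi,d\eta,dF)=(v^0+e^{-i\sigma}v^-+e^{i\sigma}v^+)\,ds,\qquad g=\frac{e^{i\sigma}+a}{1-be^{i\sigma}}.
\]
They satisfy $dF=g\,d\xi$ and $d\eta=g\,dF$. Define the real linear map $\Pi(v)=(\ov{v_1}-v_2,\,2\re v_3)$. On the real axis, $\Pi(v^0)=c'$ and $\Pi(e^{-i\sigma}v^-+e^{i\sigma}v^+)=0$. So these data define minimal surfaces $X_\tau\colon S\to\R^3$ with $X_\tau(\theta)=c(\theta)$ for every $\tau$. They also satisfy $X_\tau(\ov s)=X_{\tau+\pi}(s)$.

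For $y\geq0$ we have $d\xi=\varphi e^{-i\sigma}(1-be^{i\sigma})^2ds\neq0$, so each $X_\tau$ is an immersion. On the real axis, $|g|$ and $|g'|$ are comparable to $1$ and the length element is comparable to $\varphi$. This gives the curvature bound.

We prove embeddedness by showing that the halves $\{y>0\}$ of the surfaces $X_\tau$ foliate a neighborhood of $c$ that contains a fixed cylinder.

\begin{claim}\label{jacobi}
If $\delta$ is small and $Y_0$ is large, then $\nu\cdot\partial_\tau X_\tau\neq0$ for $0<y\leq Y$.
\end{claim}

\begin{proof}
Differentiate in $\tau$, and integrate by parts along the vertical segment from $\theta$ to $s$. Since $\partial_\theta X_\tau$ is tangent, we get
\begin{equation}\label{jac}
-\nu\cdot\partial_\tau X_\tau=\nu\cdot\Pi(v^0(s))+\nu\cdot\Pi\int_\theta^s\big(e^{-i\sigma}(v^-)'+e^{i\sigma}(v^+)'\big)\,ds,
\end{equation}
where $\nu=\nu(s)$.

Let $P=\re\varphi(s)$ and $\gamma=e^{-Y/2}$. By (i), $|\varphi|$ and $\re\varphi$ each change by a factor of at most $e^\delta$ per unit length. Since $\varphi(\theta)$ is real, $\gamma|\varphi|\leq e^{-Y/4}P$ on the whole segment. By (ii), the first term on the right of \eqref{jac} differs from $2(1-e^{-2y})P$ by $O(\gamma|\varphi|)$. This difference vanishes at $y=0$, and its $y$-derivative is $O(\gamma|\varphi|)$ for $y\leq1$. So
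\[
\nu\cdot\Pi(v^0(s))=2(1-e^{-2y})P+O\big(e^{-Y/4}\min\{1,y\}\,P\big).
\]

Consider the integrand at $s'=\theta+iy'$, where $0\leq y'\leq y$. For complex numbers $k$ and $\alpha$,
\[
\nu\cdot\Pi\big(k(1,\alpha^2,\alpha)\big)=2\re\big[k\,(\alpha-g)(1+\ov g\alpha)\big].
\]
We have $|g(s)-a(s)|\lesssim e^{-y}$. By (iii), $|a'|\leq\delta e^{-(y+Y)/2}$ in the upper half of $S$, and so $|a(s')-a(s)|\leq2\delta e^{-(y'+Y)/2}$. Hence the part $\varphi'(1,a^2,a)$ of $(v^-)'$ contributes
\[
O\big(\delta e^{-(y-y')/2}\re\varphi(s')\big).
\]
By (iii), the part $\varphi(0,2aa',a')$ satisfies the same bound. The term containing $(v^+)'$ contributes
\[
O\big(e^{-y'}(e^{-y}|\varphi'(s')|+\gamma|\varphi(s')|)\big).
\]
Since $\re\varphi(s')\leq e^{\delta(y-y')}P$, the last term of \eqref{jac} is $O\big((\delta+e^{-Y/4})\min\{1,y\}P\big)$. The claim follows.
\end{proof}

Define
\[
\Psi(\theta,ye^{i\tau})=X_\tau(\theta+iy),\qquad0\leq y\leq Y(\theta).
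\]
The part of $X_\tau$ that is independent of $\tau$ is even in $y$. The remaining part is odd in $y$ and real linear in $e^{i\tau}$. Both parts are real analytic, so $\Psi$ is smooth, including at $y=0$. At $y=0$, the vector $\partial_yX_\tau$ is nonzero and orthogonal to $c'$ for every $\tau$, so $d\Psi$ is invertible. For $y>0$, $d\Psi$ is invertible by Claim~\ref{jacobi}.

By (i), $\int_0^Y\varphi e^y\,dy$ has modulus $1+O(\delta+e^{-Y/2})$. By (ii), the other terms of $\int d\xi$ and $\int d\eta$ over the segment are small. So $|z|\geq1/2$ where $y=Y$. Also $|\Psi-c(\theta)|\lesssim1$, and the height of $c(\theta)$ tends to $\pm\infty$ as $\theta\to\pm\infty$. Thus $\Psi$ is a proper local diffeomorphism over the cylinder $\{|z|<1/2\}$, and hence a covering. The cylinder is simply connected, so $\Psi$ is injective on the component of its preimage that contains the axis $y=0$.

Let $\Omega$ be the component of $X_0^{-1}(\B(1/2))$ that contains $0$. The map $X_0$ is the restriction of $\Psi$ to the plane where $ye^{i\tau}$ is real, so it is injective on $\Omega$. The set $\Omega$ has compact closure in the interior of $S$, and it is simply connected by the maximum principle. So $D=X_0(\Omega)$ is the required disk.
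\end{proof}

\subsection{The examples.}

\begin{proof}[Proof of Theorem~\ref{example}]
Fix $\delta$ and $Y_0$ as in Proposition~\ref{embed}, with $\delta\leq1/8$. We first choose the data for one gap. For small $d>0$, put
\[
\lambda=\log(1/d),\qquad\mu=\lambda^{2/3},\qquad L=\lambda+\mu,
\]
and define
\[
P_L(s)=\frac L{s^2+L^2}=\frac12\Big(\frac1{L+is}+\frac1{L-is}\Big),\qquad\Theta(t)=\int_0^te^{-x^2}dx,
\]
\[
\varphi_d=d\,(P_L+P_{2L}),\qquad
a_d(s)=\kappa d\,\Big[\Theta\Big(\frac{s-i\lambda}\mu\Big)-\Theta\Big(\frac{s-i\lambda}\lambda\Big)\Big].
\]
Here $\kappa>0$ is a small absolute constant. The function $a_d$ decays rapidly as $\theta\to\pm\infty$ in horizontal strips.

\begin{claim}\label{shift}
For small $d$, \ $\big|\int_\R a_d\varphi_d\,d\theta\big|\gtrsim\kappa d^2\log\lambda$.
\end{claim}

\begin{proof}
Since $\lambda<L$, we may move the integral to the line $y=\lambda$. There $a_d$ is real, odd in $\theta$, and positive for $\theta>0$. On the same line,
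\[
\im P_L=-\frac12\Big(\frac\theta{\mu^2+\theta^2}-\frac\theta{(L+\lambda)^2+\theta^2}\Big)
\]
is odd in $\theta$ and negative for $\theta>0$, and so is $\im P_{2L}$. Hence $a_d\im\varphi_d\leq0$ on the whole line. For $2\mu\leq\theta\leq\lambda/2$ we have $a_d\geq\kappa d/3$ and $-\im P_L\geq1/(3\theta)$. This interval contributes at least $\frac19\kappa d^2\log(\lambda/4\mu)$ to $-\im\int a_d\varphi_d$.
\end{proof}

Let $d_j=2^{1-j}d_1$, with $d_1$ small. Given $n$ and $\beta>0$, put $t_1=0$, $t_{j+1}=t_j+d_j/(2\beta)$, and
\[
\varphi(s)=\beta+\sum_{j=1}^n\varphi_{d_j}(s-t_j),\qquad a(s)=\sum_{j=1}^na_{d_j}(s-t_j).
\]

\begin{claim}\label{verify}
If $\beta$ is small enough, depending on $n$, then $\varphi$ and $a$ satisfy the hypotheses of Proposition~\ref{embed} for a suitable function $Y$.
\end{claim}

\begin{proof}
When we consider the $j$-th summand, we drop the index $j$ and measure $\theta$ from $t_j$.

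The functions $P_L$ and $P_{2L}$ have positive real part where $y^2<\theta^2+L^2$. A holomorphic function $f$ with positive real part on a disk of radius $2/\delta$ satisfies $|f'|\leq\delta\re f$ at the center. So $|\varphi_d'|\leq\delta\re\varphi_d$ on
\[
S_j=\big\{|y|\leq\max\{L,|\theta|/2\}-2/\delta\big\}.
\]
On $S_j$ we also have $|\varphi_d|\leq2d$ and
\begin{equation}\label{lower}
\re P_{2L}\gtrsim\frac\lambda{\theta^2+\lambda^2}.
\end{equation}
Therefore $|\varphi'|\leq\delta\re\varphi$ on $\bigcap_jS_j$, and there $\partial_y\log(|\varphi|e^y)\geq1-\delta$.

By \eqref{lower}, at a point of $\bigcap_jS_j$ where $|\varphi|e^y\leq1$ we have, for each $j$,
\begin{equation}\label{Y}
y\leq\lambda+2\log(|\theta|+\lambda)+O(1).
\end{equation}
The right side is less than $\max\{L,|\theta|/2\}-2/\delta$. So along each vertical line, $|\varphi|e^y$ increases to $1$ before the line leaves any $S_j$. This defines a continuous function $Y$ that satisfies (i) and \eqref{Y}. Since $|\varphi|\leq\beta+4d_1$, we have $Y\geq Y_0$.

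We check (ii) and (iii) for each summand of $a$, using
\begin{equation}\label{aprime}
|a_d'|\leq\frac{\kappa d}\mu\,e^{((y-\lambda)^2-\theta^2)/\mu^2}+\frac{\kappa d}\lambda\,e^{((y-\lambda)^2-\theta^2)/\lambda^2}.
\end{equation}
Bounds for $a_d$ follow by integrating \eqref{aprime} horizontally from infinity.

Suppose first that $|\theta|\geq\lambda^2$. By \eqref{Y}, $Y\leq|\theta|/10$, and $|y-\lambda|\leq|\theta|/2$ on $S$. So
\[
|a_d|+|a_d'|\lesssim d\,e^{-3|\theta|/4}\leq d\,e^{-7Y}.
\]
By (i), $\re\varphi\geq e^{-(1+2\delta)Y}$. Hence all such summands together contribute negligibly to (ii) and (iii).

For small $\beta$, each vertical line has $|\theta|\leq\lambda^2$ for at most one $j$. In that case $|\varphi|\leq3d$ on its part in $S$, and together with \eqref{Y} this gives $Y=\lambda+O(\log\lambda)$. Thus $|y-\lambda|\leq3\lambda$, and
\[
|a_d|+|a_d'|\lesssim d\,e^{9\lambda^{2/3}},
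\]
which gives (ii). For (iii), let $0\leq y\leq Y$ and $k=Y-y\leq2\lambda$. Since $\mu^2=\lambda^{4/3}$, we have $(y-\lambda)^2/\mu^2\leq1+k/8$. Also $\mu/2\leq L-y\leq2\mu+k$, so
\[
\re P_L\geq\frac12\,\frac{L-y}{(L-y)^2+\theta^2}\gtrsim\frac{e^{-k/8}}\mu\,e^{-\theta^2/\mu^2}.
\]
This inequality, \eqref{lower} and \eqref{aprime} give $|a_d'|\lesssim\kappa e^{k/4}\re\varphi$. Since $e^y|\varphi|\leq e^{-(1-\delta)k}$, condition (iii) holds when $\kappa$ is small.

Finally, $\int_\R|a|\varphi\,d\theta$ is small when $d_1$ and $\beta$ are small. So $|z|\leq1/4$ on $c$.
\end{proof}

Fix $n$ and let $\beta\to0$. For $j<n$ and $0<x<1$, put $\theta=t_j+x(t_{j+1}-t_j)$. Then $\varphi(\theta)\to0$. By \eqref{core} and dominated convergence, $c(\theta)$ converges to the point at fraction $x$ along a vertical segment $I_j$ of length $d_j$. This segment does not depend on $n$. If $p_j$ is the top of $I_j$ and $q_j$ is the bottom of $I_{j+1}$, then
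\[
q_j-p_j=\Big(-4\int_\R a_d\varphi_d\,d\theta,\ \ 2\int_\R\varphi_d(1-|a_d|^2)\,d\theta\Big),\qquad d=d_{j+1}.
\]
On the real axis $|a_d|\leq d^{1/2}$, and $\int_\R\varphi_d=2\pi d$. So $|q_j-p_j|$ is comparable to $d_{j+1}$. By Claim~\ref{shift}, the horizontal component of $q_j-p_j$ has length at least $c\,|q_j-p_j|\,\omega(|q_j-p_j|)$ for some $c>0$. For small $d_1$, the segments and the arc of the core curve that approximates them lie in $\B(1/4)$, and the segments converge to a point $p_\infty$.

Choose $\beta=\beta_n$ so small that, for all $j<n$ and $1/n\leq x\leq1-1/n$, we have $\varphi(\theta)\leq1/n$ and $c(\theta)$ is within $1/n$ of its limit. Let $D_n$ be the disk given by Proposition~\ref{embed}, and pass to a convergent subsequence. By the curvature bound in that proposition, the blow-up set $K$ contains the interior of every $I_j$. Since $K$ is closed, it contains every $I_j$ and the point $p_\infty$.

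Any $C^1$ curve containing $K$ is a graph $z=f(x_3)$ near $p_\infty$, and $f'$ vanishes at the height of each $p_j$. If $f'$ had modulus of continuity $o(\omega)$, the mean value theorem would contradict the lower bound on the horizontal component of $q_j-p_j$. This finishes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{be} L.~Bers. Isolated singularities of minimal surfaces. {\em Ann. of Math.}, 53:364--386, 1951.

\bibitem{cmex} T.~H. Colding and W.~P. Minicozzi~II. Embedded minimal disks: proper versus nonproper---global versus local. {\em Trans. Amer. Math. Soc.}, 356:283--289, 2004.

\bibitem{cm2} T.~H. Colding and W.~P. Minicozzi~II. The space of embedded minimal surfaces of fixed genus in a 3-manifold II; Multi-valued graphs in disks. {\em Ann. of Math.}, 160:69--92, 2004.

\bibitem{cm4} T.~H. Colding and W.~P. Minicozzi~II. The space of embedded minimal surfaces of fixed genus in a 3-manifold IV; Locally simply connected. {\em Ann. of Math.}, 160:573--615, 2004.

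\bibitem{cmcy} T.~H. Colding and W.~P. Minicozzi~II. The Calabi--Yau conjectures for embedded surfaces. {\em Ann. of Math.}, 167:211--243, 2008.

\bibitem{gl} G.~Glaeser. \'Etude de quelques alg\`ebres tayloriennes. {\em J. Analyse Math.}, 6:1--124, 1958.

\bibitem{hw} D.~Hoffman and B.~White. Sequences of embedded minimal disks whose curvatures blow up on a prescribed subset of a line. {\em Comm. Anal. Geom.}, 19:487--502, 2011.

\bibitem{kl} S.~J. Kleene. A minimal lamination with Cantor set-like singularities. {\em Proc. Amer. Math. Soc.}, 140:1423--1436, 2012.

\bibitem{me} W.~H. Meeks~III. Regularity of the singular set in the Colding--Minicozzi lamination theorem. {\em Duke Math. J.}, 123:329--334, 2004.

\bibitem{mr} W.~H. Meeks~III and H.~Rosenberg. The uniqueness of the helicoid. {\em Ann. of Math.}, 161:727--758, 2005.

\bibitem{mt} W.~H. Meeks~III and G.~Tinaglia. Limit lamination theorem for $H$-disks. arXiv:1510.05155.

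\bibitem{mw} W.~H. Meeks~III and M.~Weber. Bending the helicoid. {\em Math. Ann.}, 339:783--798, 2007.

\bibitem{wh} B.~White. Curvatures of embedded minimal disks blow up on subsets of $C^1$ curves. {\em J. Differential Geom.}, 100:389--394, 2015.

\bibitem{yo} L.~C. Young. An inequality of the H\"older type, connected with Stieltjes integration. {\em Acta Math.}, 67:251--282, 1936.

\end{thebibliography}

\end{document}
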